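\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\delineated}[1]{\medskip\noindent{\em #1.}}

\title{Online Stochastic Matching with Integral Rates: Beating $1-e^{1-e}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feldman, Mehta, Mirrokni and Muthukrishnan gave a $0.67$-approximation for online bipartite matching with known i.i.d.\ arrivals and integral arrival rates. The best ratio known today is $1-e^{1-e}\simeq0.8206$, due to D\"utting, Feldman and Molina. It is optimal for arbitrary rates, and their algorithm does not run in polynomial time.

Our main result is a polynomial-time $0.827$-approximation for integral rates, so this case is strictly easier than the general one. For arbitrary rates we reach the optimal ratio $1-e^{1-e}$ in polynomial time. Both guarantees hold with high probability, and both extend to edge weights with free disposal, where the previous ratio was $0.706$. We also show that $1-1/e^2$, the standing upper bound for integral rates, is not the optimal ratio.

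The algorithms solve one flow problem per arrival, on the expected instance, with advertiser capacities that grow over time. For integral rates we round these capacities to random integers. Every marginal value is then constant between consecutive integers, and it follows that the flow can deteriorate quickly only while it exceeds our bound on the optimum.
\end{abstract}

\section{Introduction}

Online matching is commonly described in terms of display advertising, and we keep that vocabulary.

\medskip
\noindent{\em (Online Stochastic Matching)} We know a bipartite graph between advertisers $A$ and impression types $I$, and rates $\lambda_i>0$ with $\sum_i\lambda_i=n$. Then $n$ impressions arrive, each independently of type $i$ with probability $\lambda_i/n$. Each must at once be given to an unmatched neighbor or discarded. The result is compared with the largest matching in hindsight.\hfill$\square$

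\medskip
The rates are {\em integral} if every $\lambda_i$ is an integer. This is the setting in which Feldman, Mehta, Mirrokni and Muthukrishnan~\cite{FMMM} obtained $0.67$, passing the ratio $1-1/e$ that is optimal against an adversary~\cite{KVV}. Their bound was raised to $0.699$~\cite{BK}, $0.705$~\cite{MOS}, $0.729$~\cite{JL} and $0.7299$~\cite{BSSX}. Manshadi, Oveis Gharan and Saberi~\cite{MOS} showed that no algorithm exceeds $1-1/e^2\simeq0.8647$, and this has remained the best upper bound for integral rates (see~\cite{FLW}).

For arbitrary rates the optimal ratio is now known. Chierichetti, Giacchini, Panconesi and Vattani~\cite{CGPV} proved an upper bound of $1-e^{1-e}\simeq0.8206$. D\"utting, Feldman and Molina~\cite{DFM} recently matched it, with an algorithm that is not polynomial-time. Theirs is also the best ratio known for integral rates.

The instance of~\cite{CGPV} is built from types of tiny rate. Can one beat $1-e^{1-e}$ in the original, integral setting? We show that one can.

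\subsection{Our Results and Techniques.}
\begin{itemize}
\item For integral rates, we give a polynomial-time algorithm with ratio greater than $0.827$ (Theorem~\ref{thm:main}). It also handles edge weights with free disposal.
\item For arbitrary rates, we give a polynomial-time algorithm with ratio $1-e^{1-e}$, again for edge weights with free disposal (Theorem~\ref{thm:general}). This determines the optimal ratio for that problem.
\item For integral rates, the optimal ratio is strictly below $1-1/e^2$, even without weights (Theorem~\ref{thm:hard}). The margin is extremely small; the point is to rule out the natural candidate for the answer.
\end{itemize}
We do not determine the optimal ratio for integral rates.

At time $t\in[0,1]$, our first algorithm routes the expected arrivals optimally, with capacity $e^t$ at each advertiser, and sends the current impression along this flow. We compare it with a second flow problem, whose capacities are $e^t-1$ plus independent exponential variables. At time $0$ the expected value of the second problem is the expected offline optimum, by an identity of~\cite{DFM}. At all times it is at most our rate of gain, by concavity. We show that it decreases slowly.

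The second algorithm raises the capacities a little faster and rounds each to a random adjacent integer. With integral rates, the same two marginal values then control both the loss in the flow caused by an assignment and the slack in the concavity step. A potential function pays for the former with the latter.

\subsection{Other Related Work.}
The closest work is~\cite{DFM}. The identity between Poisson arrivals and exponential capacities (Fact~\ref{fact:dual}), including its edge-weighted form, is theirs. The curve $e^t-1$, shifted exponential capacities and a potential argument also appear in their analysis. Their policy follows the posterior mean of an offline allocation. Its guarantee holds for each advertiser separately, so it covers vertex weights, but they leave guarantees for edge weights open. Our algorithms compute no posterior.

The best earlier polynomial-time ratios that we know of for arbitrary rates are due to Huang, Shu and Yan~\cite{HSY}: $0.716$ without weights or with vertex weights, and $0.706$ for edge weights with free disposal, a model introduced in~\cite{FKMMP}. They also show that without free disposal no algorithm reaches $0.703$ on edge-weighted instances with arbitrary rates. The idea of guiding online choices by an integral flow with enlarged capacities goes back to~\cite{FMMM}. The passage between Poisson and i.i.d.\ arrivals is studied in~\cite{HS,DFM}.

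\section{Preliminaries}

We work throughout with weights $w_{ia}\in[0,1]$ and {\em free disposal}: an advertiser may receive several impressions and keeps the heaviest. Its {\em holding} $v_a$ is the weight it currently keeps, initially $0$. The algorithm earns the final value $\ALG$ of $|v|=\sum_av_a$, and $\OPT$ is the maximum weight of a matching between the advertisers and the realized impressions. Our algorithms assign $i$ to $a$ only if $\delta_{ia}:=w_{ia}-v_a$ is positive. On unweighted instances ($w_{ia}\in\{0,1\}$) and vertex-weighted instances they therefore never dispose of anything, and they build an ordinary matching.

In the {\em Poisson model}, the types arrive as independent Poisson processes of rates $\lambda_i$ during $[0,1]$. We describe our algorithms in this model. To run them on $n$ i.i.d.\ impressions, draw $N\sim\Po(n)$ and $N$ sorted uniform times, attach these times to the impressions in order, and discard any impressions after the $N$th. An algorithm {\em achieves ratio $\alpha$} if on every instance
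\begin{itemize}
\item[(a)] in the Poisson model, $\E[\ALG]\ge\alpha\,\E[\OPT]$; and
\item[(b)] in the i.i.d.\ model, for each fixed $\epsilon>0$, we have $\ALG\ge\alpha\,\OPT-\epsilon n$ with probability $1-e^{-\Omega(n)}$.
\end{itemize}
When $\OPT=\Omega(n)$, statement (b) is the form of guarantee proved in~\cite{FMMM}. Expectations refer to the Poisson model unless we say otherwise.

\subsection{Flows and Potentials.}
We need three facts, all proved in Appendix~\ref{app:facts}. For holdings $v$ and capacities $c\in\mathbb{R}_{\ge0}^A$, let
\[
F(v,c)=\max\Big\{\sum_{i,a}(w_{ia}-v_a)x_{ia}\;:\;x\ge0,\ \ \sum_ax_{ia}\le\lambda_i\ \ \forall i,\ \ \sum_ix_{ia}\le c_a\ \ \forall a\Big\}.
\]
Without weights, this is a maximum flow from the types to the unmatched advertisers. As a function of $c$ it is concave, nondecreasing and piecewise linear. By {\em the} optimal flow we mean the output of a fixed deterministic solver, run after deleting the pairs with $\delta_{ia}\le0$. A scalar in place of $c$ stands for a constant vector, and $\eta=(\eta_a)$ denotes independent exponential variables of mean $1$.

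\begin{fact}[D\"utting, Feldman and Molina~\cite{DFM}]\label{fact:dual}
$\E[\OPT]\le\E\,F(0,\eta)$.
\end{fact}

They prove equality. We include a short proof of the direction we use.

For $z>0$, let the {\em price} $\pi_a(z)$ be the left derivative of $F$ with respect to $c_a$, at $c_a=z$. The function $\pi_a$ is nonnegative and nonincreasing. It depends on $v$ and on the capacities of the {\em other} advertisers.

\begin{fact}\label{fact:price}
\begin{itemize}
\item[(i)] Raising $v_a$ by $\delta>0$ lowers $F(v,c)$ by $\int_0^{c_a}\min\{\pi_a(z),\delta\}\,dz$.
\item[(ii)] If all $c_a>0$, then $F(v,c')\le F(v,c)+\sum_a\pi_a(c_a)(c'_a-c_a)$ for every $c'$, where the prices are taken at $c$.
\item[(iii)] If the rates and the capacities of the other advertisers are integers, then $\pi_a$ is constant on $(j,j+1]$ for each integer $j\ge0$.
\end{itemize}
\end{fact}

Consider an algorithm that, at time $t$ and with holdings $v$, assigns type $i$ to advertiser $a$ at rate $\bar x_{ia}(t,v)$, where $\sum_a\bar x_{ia}\le\lambda_i$. Let $v^{ia}$ be $v$ with $v_a$ replaced by $w_{ia}$. The {\em drift} of a function $H(t,v)$ is
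\[
\LL H=\partial_tH+\sum_{i,a}\bar x_{ia}\,\big(H(t,v^{ia})-H(t,v)\big).
\]
Statements about drifts are meant for all $v$ and almost all $t$.

\begin{fact}\label{fact:pot}
Let $\Psi(t,v)$ be absolutely continuous in $t$, apart from finitely many upward jumps. Suppose that $\Psi(0,0)\ge\alpha\,\E[\OPT]$, that $\Psi(1,v)=|v|$, that $\LL\Psi\ge0$, and that one assignment changes $\Psi$ by at most $3$. Then the algorithm achieves ratio $\alpha$.
\end{fact}

\section{Hardness}

In the instance of~\cite{MOS}, each of $m$ advertisers has a private type of rate $1$, and further types of total rate $m/e$ are adjacent to everyone. Offline, almost all advertisers can be matched. Online, a $1/e^2$ fraction is missed.

We divide the advertisers into groups of size $d$, and for each group we restrict one unit of the flexible rate to that group. Both sides now lose something, since a group may be full when its own impression comes. Offline, only private impressions have to take precedence, and the loss per group is roughly $(1-1/e)^d\simeq e^{-0.459d}$. An online algorithm, however, must place flexible impressions long before the end, and we show that its loss per group is at least of order $e^{-0.449d}$. For large $d$ the online loss dominates. Appendix~\ref{app:hard} has the calculation.

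\begin{theorem}\label{thm:hard}
There are $\epsilon_0>0$ and unweighted instances with integral rates, with $n\to\infty$ and $\E[\OPT]=\Omega(n)$, on which every online algorithm has $\E[\ALG]\le(1-1/e^2-\epsilon_0)\,\E[\OPT]$. This holds in both arrival models.
\end{theorem}

\section{Flow Algorithms for Online Matching}

We first treat arbitrary rates. This gives the optimal ratio for that case and supplies the bound on $\OPT$ on which the main algorithm builds. Both algorithms solve one transportation problem per arrival.\footnote{Running times are polynomial in $n$ and the size of the type graph. We treat arrival times, and the fixed instance-independent functions of time used below, as exact real numbers.}

\subsection{``Growing Capacities'' Algorithm: a $(1-e^{1-e})$-Approximation.}

\delineated{Algorithm} When an impression of type $i$ arrives at time $t$, compute the optimal flow $x$ for $F(v,e^t)$. Assign the impression to $a$ with probability $x_{ia}/\lambda_i$, and discard it with the remaining probability.

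\delineated{Bounding $\ALG$} Here $\bar x=x$, so the rate of gain $R:=\LL|v|=\sum_{i,a}\bar x_{ia}\delta_{ia}$ equals $F(v,e^t)$.

\delineated{Bounding $\OPT$} For an increasing, continuously differentiable function $Y$ with $Y(0)=0$, define
\[
U(t,v)=\E\,F\big(v,\,Y(t)+\eta\big).
\]
Fact~\ref{fact:dual} says that $\E[\OPT]\le U(0,0)$. The following lemma, which serves both algorithms, limits how fast $U$ can fall.

\begin{lemma}\label{lem:U}
If $\sum_i\bar x_{ia}\le Y'(t)$ for every $a$, then $\LL U\ge-YR$.
\end{lemma}

\begin{proof}
Take prices at the capacities $Y+\eta$, and let $Q_a=\E\,\pi_a(Y+\eta_a)\ge0$. Since $F$ is Lipschitz and almost surely differentiable at $Y+\eta$, we have $\partial_tU=Y'\sum_aQ_a$. By Fact~\ref{fact:price}(i), assigning $i$ to $a$ lowers $U$ by at most
\[
Y\delta_{ia}+\E\int_0^{\eta_a}\pi_a(Y+z)\,dz
=Y\delta_{ia}+\E\int_0^\infty e^{-z}\pi_a(Y+z)\,dz
=Y\delta_{ia}+Q_a .
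\]
Both equalities use that the function $\pi_a$ is independent of $\eta_a$. Hence $\LL U\ge-YR+\sum_aQ_a\big(Y'-\sum_i\bar x_{ia}\big)\ge-YR$.
\end{proof}

\delineated{Combining the Bounds} Take $Y=e^t-1$. Then $Y'=e^t$, so Lemma~\ref{lem:U} applies. Also $\E[Y+\eta_a]=e^t$, so $U\le R$ by concavity. Let
\[
W(t)=e^{-t}\big(1-e^{Y(t)-Y(1)}\big),\qquad \Psi=|v|+WU .
\]
Then $0\le W\le1$, $W(1)=0$, $W(0)=1-e^{1-e}$ and $W'=YW-1<0$. Therefore
\[
\LL\Psi\ \ge\ R+W'U-WYR\ \ge\ R\,(1+W'-WY)=0 .
\]
An assignment raises $|v|$ by at most $1$ and, by Fact~\ref{fact:price}(i), lowers $U$ by at most $1+Y<3$. So Fact~\ref{fact:pot} applies with $\alpha=W(0)$.

\delineated{Tightness} By~\cite{CGPV} (see also~\cite{DFM}), no online algorithm has a ratio above $1-e^{1-e}$ on all unweighted instances with arbitrary rates. We have proved:

\begin{theorem}\label{thm:general}
For arbitrary rates and edge weights with free disposal, the growing capacities algorithm runs in polynomial time and achieves ratio $1-e^{1-e}$. No online algorithm achieves a larger ratio.
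\end{theorem}

\subsection{``Rounded Capacities'' (RC) Algorithm: Beating $1-e^{1-e}$.}

We now exploit the slack in the inequality $U\le R$.

\begin{theorem}\label{thm:main}
For integral rates and edge weights with free disposal, the RC algorithm runs in polynomial time and achieves a ratio
\[
\alpha\ >\ 0.827\ >\ 1-e^{1-e}.
\]
In particular, on unweighted instances with $n$ i.i.d.\ arrivals and $\OPT=\Omega(n)$, we have $\ALG/\OPT\ge0.827$ with probability $1-e^{-\Omega(n)}$.
\end{theorem}

\subsubsection{The RC Algorithm.}
The capacities will have mean $1+Y+\sigma$, where the surplus $\sigma$ depends on the fractional part of $Y$. Appendix~\ref{app:sigma} gives $\sigma$ explicitly and verifies the following properties.

\begin{fact}\label{fact:sigma}
There is a continuous, piecewise polynomial function $\sigma:[0,1]\to[0,\frac1{20}]$, vanishing exactly at $0$ and $1$, with the following properties. Put
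\[
p=y+\sigma(y),\qquad g=p\,(y-\ln p)-y,\qquad \nu=y+\sigma(y)-\sigma'(y).
\]
\begin{itemize}
\item[(i)] For $0<y<1$ we have $p\le1$ and $g>0$, and $\nu\ge\sigma/g$ wherever $\sigma'$ exists.
\item[(ii)] The solution of $Y'=1+Y+\sigma(Y-\lfloor Y\rfloor)$, $Y(0)=0$, satisfies $1.7546<Y(1)<2$.
\end{itemize}
\end{fact}

From now on $Y$ is this solution, and
\[
\alpha:=1-e^{-Y(1)}>1-e^{-1.7546}>0.827 .
\]
At time $t$ we write $k=\lfloor Y\rfloor\in\{0,1\}$ and $y=Y-k$, and we evaluate $\sigma,p,g,\nu$ at $y$. Let $\rho=Y'=k+1+p\le3$.

When an impression of type $i$ arrives at time $t$, the algorithm proceeds as follows.
\begin{itemize}
\item Independently for each advertiser, and afresh at each arrival, set $C_a=k+2$ with probability $p$ and $C_a=k+1$ otherwise.
\item Compute the optimal flow $x$ for $F(v,C)$.
\item Assign the impression to $a$ with probability $x_{ia}/\lambda_i$, and discard it with the remaining probability.
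\end{itemize}

\subsubsection{Performance of the RC Algorithm.}
The assignment rates are $\bar x=\E_C[x]$. So the rate of gain is $R(t,v)=\E_CF(v,C)$, and $\sum_i\bar x_{ia}\le\E\,C_a=\rho$. In particular, Lemma~\ref{lem:U} applies. With prices taken at the capacities $C$, define
\[
P_1=\sum_a\E\,\pi_a(k+1),\qquad P_2=\sum_a\E\,\pi_a(k+2),
\]
so that $P_1\ge P_2\ge0$. The next lemma is the only place where we use integrality.

\begin{lemma}\label{lem:R}
$\LL R\ \ge\ -kR-\rho\,\big[(P_1-P_2)+\nu P_2\big]$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:price}(iii), raising $C_a$ from $k+1$ to $k+2$ raises $F$ by exactly $\pi_a(k+2)$. Thus $\partial R/\partial p=P_2$, and $\partial_tR=\rho(1+\sigma')P_2$.

Now suppose $i$ is assigned to $a$. In the integral of Fact~\ref{fact:price}(i), bound the integrand by $\delta_{ia}$ on $(0,k]$ and by the price above $k$. By Fact~\ref{fact:price}(iii), $F(v,C)$ falls by at most
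\[
k\delta_{ia}+\pi_a(k+1)+\mathbf 1\{C_a=k+2\}\,\pi_a(k+2).
\]
The function $\pi_a$ is independent of $C_a$. Taking expectations and summing with the rates $\bar x_{ia}$ gives
\[
\LL R\ \ge\ \rho(1+\sigma')P_2-kR-\rho\,(P_1+pP_2).
\]
This is the claim, because $\nu=p-\sigma'$.
\end{proof}

\subsubsection{Bound on the optimal solution.}
As before, $U$ carries our bound on the optimum. We show that it lies below $R$ by an amount that depends on the same two quantities. Let $D=R-U$. By concavity and monotonicity of $F$ we have $D\ge0$ when $y=0$, since then $C_a=1+Y$ for all $a$.

\begin{lemma}\label{lem:gap}
For $0<y<1$ we have $D\ \ge\ g\,(P_1-P_2)+\sigma P_2\ \ge\ 0$.
\end{lemma}

\begin{proof}
Let $\xi=Y+\eta$, and couple $C$ to it by setting $C_a=k+2$ exactly when $\eta_a>\ln(1/p)$. Then $\E[C_a-\xi_a]=\sigma$. By memorylessness,
\[
\E\big[(C_a-\xi_a)\mathbf 1\{C_a=k+2\}\big]=p\,\big(k+2-Y-\ln(1/p)-1\big)=p\,(1-y+\ln p)=\sigma-g .
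\]
Hence $\E\big[(C_a-\xi_a)\mathbf 1\{C_a=k+1\}\big]=g$. Fact~\ref{fact:price}(ii) gives
\[
F(v,C)-F(v,\xi)\ \ge\ \sum_a\pi_a(C_a)\,(C_a-\xi_a).
\]
Since the function $\pi_a$ is independent of $\eta_a$, the right side has expectation $gP_1+(\sigma-g)P_2$.
\end{proof}

Put $\mu=\rho\nu/\sigma>0$. By Fact~\ref{fact:sigma}(i) we have $\mu g\ge\rho$, and by definition $\mu\sigma=\rho\nu$. Lemmas~\ref{lem:U}, \ref{lem:R} and~\ref{lem:gap} therefore yield
\begin{equation}\label{eq:system}
\LL|v|=R,\qquad \LL U\ge-YR,\qquad \LL R\ge-kR-\mu D,\qquad D\ge0 .
\end{equation}

\subsubsection{Proof of Theorem~\ref{thm:main}.}
We combine the inequalities~\eqref{eq:system} using time-dependent multipliers. Let $t_1$ be the time at which $Y=1$, and call $[0,t_1)$ and $[t_1,1]$ the two {\em phases}. The function $\mu$ is locally bounded in the interior of each phase. For $t\le s$, let $\Theta(t,s)=\exp(-\int_t^s\mu)\in[0,1]$ if $t$ and $s$ lie in the same phase, and let $\Theta(t,s)=0$ otherwise. Consider the equation
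\begin{equation}\label{eq:gamma}
\gamma(t)=1-\int_t^1\big(Y(t)-y(t)\Theta(t,s)\big)\,\gamma(s)\,ds .
\end{equation}
Its kernel lies between $0$ and $Y(t)\le3t$, and $3t(1-t)\le\frac34$. So the right side maps the measurable functions $[0,1]\to[0,1]$ to themselves, and is a contraction in the supremum norm. Let $\gamma$ be its fixed point, and define
\[
W(t)=\int_t^1\gamma(s)\,ds,\qquad b(t)=\int_t^1\Theta(t,s)\gamma(s)\,ds .
\]
Then $0\le b\le W\le1$ and $W(1)=b(1)=0$. Almost everywhere,
\begin{equation}\label{eq:mult}
W'=-\gamma,\qquad b'=\mu b-\gamma,\qquad \gamma=1-YW+yb .
\end{equation}
On each phase $b$ is continuous, and in the interior it is locally Lipschitz with $b'\ge-1$. Being bounded, it is therefore absolutely continuous on each phase. Its left limit at $t_1$ is $0$, so any jump there is upward.

Our potential is
\[
\Psi=|v|+(W-b)\,U+b\,R=|v|+WU+bD .
\]
As $D\ge0$, any jump of $\Psi$ at $t_1$ is upward, and $\Psi(0,0)\ge W(0)\,\E[\OPT]$ by Fact~\ref{fact:dual}. The coefficients $W-b$ and $b$ are nonnegative, so~\eqref{eq:system} and~\eqref{eq:mult} give
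\begin{align}
\LL\Psi&\ge R+W'U+b'D-(W-b)YR-b\,(kR+\mu D)\nonumber\\
&=R\,(1+W'-YW+yb)+D\,(b'-W'-\mu b)=0 .\label{eq:drift}
\end{align}
An assignment raises $|v|$ by at most $1$ and lowers each of $U$ and $R$ by at most $3$, so it changes $\Psi$ by at most $3$. By Fact~\ref{fact:pot}, the algorithm achieves ratio $W(0)$.

It remains to evaluate $W(0)$. In place of $|v|,U,R,D$, consider the deterministic functions
\[
V_*=1-e^{-Y},\qquad U_*=(1+Y)e^{-Y},\qquad R_*=\rho e^{-Y},\qquad D_*=R_*-U_*=\sigma e^{-Y}.
\]
They satisfy $V_*'=R_*$, $\;U_*'=-YR_*$ and
\[
R_*'=\rho\,(1+\sigma'-\rho)\,e^{-Y}=-\rho\,(k+\nu)\,e^{-Y}=-kR_*-\mu D_* .
\]
So the computation~\eqref{eq:drift} holds for them with equality. Since $D_*$ vanishes at $0$ and at $t_1$, the function $V_*+WU_*+bD_*$ is constant on $[0,1]$ and equals $W(0)$ at time $0$. At time $1$ it equals $1-e^{-Y(1)}$. Hence $W(0)=\alpha$.\hfill$\square$

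\subsubsection{Tightness of the analysis for the RC Algorithm.}
Take $m$ advertisers and a single type of rate $3m$ adjacent to all of them, with unit weights. Every optimal flow saturates all unmatched advertisers, so each of them is matched at rate $\rho(t)$. Thus $\E[\ALG]=(1-e^{-Y(1)})\,m=\alpha m$, while $\E[\OPT]=m-o(m)$. So $\alpha$ is the exact ratio of the algorithm as stated.

\section{Concluding Remarks}

\noindent{\bf The optimal ratio for integral rates.}
It lies strictly between $0.827$ and $1-1/e^2$, and its value remains open. The last example shows that the RC algorithm discards impressions that it could use. We impose the capacities because Lemma~\ref{lem:U} needs them, and an analysis that lets $Y$ vary between advertisers might do better.

\medskip
\noindent{\bf Edge weights without free disposal.}
Free disposal is what makes an assignment lower the weights at an advertiser by exactly the amount gained, which Lemma~\ref{lem:U} relies on. By the upper bound of~\cite{HSY}, Theorem~\ref{thm:general} fails without it. It would be interesting to see what ratio a flow potential gives in that model.

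\appendix

\section{Flows and Potentials}\label{app:facts}

\begin{proof}[Proof of Fact~\ref{fact:dual}]
We use a volume computation for spanning trees, of the kind found in~\cite{Pos}. Let $V(s,c)$ be the value of the program defining $F(0,c)$ when the supplies $\lambda$ are replaced by $s$. Then $\OPT=V(\Po(\lambda),1)$, where $\Po(s)$ denotes a vector of independent Poisson variables. Both sides of the claim are continuous in $w$, so we may take $w$ generic.

Add a root $r$, and regard the slack of each constraint as an edge from its vertex to $r$. The bases of the program are then the spanning trees on $I\cup A\cup\{r\}$. Call a tree $T$ {\em good} if its dual solution is feasible, and let $u^T\ge0$ be its vector of dual values on the types. These notions do not depend on $(s,c)$. For every $(s,c)\ge0$, some good tree is primal feasible. By genericity no non-tree edge has zero reduced cost, so such a tree gives the unique optimal flow.

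Let $d_i$ be the number of children of type $i$ in $T$. Let $K_T$ be the set of integer vectors $N$ such that $N_i\ge d_i$ when the parent of $i$ is $r$, and $N_i=d_i$ otherwise.

{\em Step 1: for $s>0$, the tree $T$ is primal feasible for $(s,\eta)$ with probability $\Pr[\Po(s)\in K_T]$.}
Let $z_a$ be the value on the edge from advertiser $a$ to its parent, and let $Z_i$ be the sum of $z_a$ over the children of $i$. The edge from $i$ to its parent has value $s_i-Z_i$, so
\[
\eta_a=z_a+\sum_{i\text{ child of }a}(s_i-Z_i).
\]
This change of variables is triangular with Jacobian $1$. Feasibility means that $z\ge0$ and $Z_i\le s_i$ for all $i$. Moreover,
\[
\sum_a\eta_a=\sum_{a\text{ child of }r}z_a+\sum_{i\text{ child of }r}Z_i+\sum_{\text{other }i}s_i .
\]
So the integral of the density $e^{-\sum_a\eta_a}$ over the feasible region factors. An advertiser that is a child of $r$ contributes $1$. A type that is a child of $r$ contributes the probability that $d_i$ exponential variables sum to at most $s_i$, which is $\Pr[\Po(s_i)\ge d_i]$. Any other type contributes $e^{-s_i}s_i^{d_i}/d_i!$. This proves the step.

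Almost surely, a feasible tree has positive values on all its edges. A feasible good tree is then the support of the unique optimum, so exactly one good tree is feasible, and $\nabla_sV(s,\eta)=u^T$ for that tree.

{\em Step 2: every integer vector $N\ge0$ lies in $K_T$ for a good tree $T$ whose dual solution is optimal for $(N,1)$.}
Choose a good $T$ that is feasible for $(N+\epsilon,1)$ for arbitrarily small $\epsilon>0$. Its dual solution is optimal for $(N,1)$ by continuity. The edge from type $i$ to its parent carries the total supply minus the total capacity in the subtree of $i$. This is an integer $j_i$ plus a small positive multiple of $\epsilon$, so $j_i\ge0$. If the parent is an advertiser, the value is at most $1$, so $j_i=0$. This applies to all grandchildren of any type $i$, which gives $j_i=N_i-d_i$. Hence $N\in K_T$.

For such a tree, weak duality shows that adding one impression of type $i$ raises $V(N,1)$ by at most $u_i^T$. So for $0<\theta\le1$, Steps 2 and 1 give
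\[
\frac{d}{d\theta}\,\E\,V(\Po(\theta\lambda),1)\ \le\ \sum_{T\text{ good}}\Pr[\Po(\theta\lambda)\in K_T]\,\langle\lambda,u^T\rangle\ =\ \frac{d}{d\theta}\,\E\,V(\theta\lambda,\eta).
\]
Both expectations vanish at $\theta=0$, and we integrate up to $\theta=1$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:price}]
Let $f(z)$ be the value of $F$ when $c_a=z$ and everything else is fixed.

(i) Raising $v_a$ charges $\delta$ per unit of flow into $a$. The new value is therefore
\[
\max_{0\le z\le c_a}\big(f(z)-\delta z\big)=f(0)+\int_0^{c_a}(\pi_a(z)-\delta)^+\,dz,
\]
while the old value is $f(0)+\int_0^{c_a}\pi_a(z)\,dz$.

(ii) This is the lattice property of assignment prices~\cite{SS}. By duality,
\[
F(v,c)=\min_{u\in[0,1]^A}\Big\{\sum_i\lambda_ih_i(u)+\sum_ac_au_a\Big\},\qquad h_i(u)=\max_a\,(w_{ia}-v_a-u_a)^+ .
\]
We have $h_i(u\wedge u')=\max\{h_i(u),h_i(u')\}$ and $h_i(u\vee u')\le\min\{h_i(u),h_i(u')\}$. So the objective is submodular, and it has a coordinatewise largest minimizer $u^*$. The left derivative of $F$ in $c_a$ is the largest value of $u_a$ among the minimizers, so $u_a^*=\pi_a(c_a)$ for all $a$. Using $u^*$ as a dual solution for $c'$ proves the claim.

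(iii) Let $j<z<j+1$, and let $x$ be optimal for $c_a=z$. If $x$ sends at most $j$ into $a$, then $f(z)=f(j)$. Otherwise, by integrality of network flows, $x$ is a convex combination of integral flows that obey the other constraints and send $j$ or $j+1$ into $a$. Those sending $j+1$ have total weight at most $z-j$. In both cases $f(z)\le f(j)+(z-j)(f(j+1)-f(j))$. Concavity gives the reverse inequality, so $f$ is linear on $[j,j+1]$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:pot}]
The holdings form a Markov jump process on a finite set, with total jump rate at most $n$. By Dynkin's formula, $\Psi(t,v(t))$ is a submartingale. This gives (a).

For $0<\theta\le\frac13$, the inequality $e^z\le1+z+z^2$ for $|z|\le1$ gives $\LL e^{-\theta\Psi}\le9\theta^2n\,e^{-\theta\Psi}$. Hence $\E\,e^{-\theta(\ALG-\Psi(0,0))}\le e^{9\theta^2n}$. For $0<\epsilon\le1$, taking $\theta=\epsilon/18$ shows that in the Poisson model
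\[
\Pr\big[\ALG<\alpha\,\E[\OPT]-\epsilon n\big]\le e^{-\epsilon^2n/36}.
\]
Couple the two models by giving them the first $N$ and the first $n$ terms of one i.i.d.\ sequence. Then each of $\ALG$ and $\OPT$ differs between the models by at most $|N-n|$. This quantity has mean at most $\sqrt n$, and it exceeds $\epsilon n$ with probability $e^{-\Omega(n)}$. Finally, changing one impression changes $\OPT$ by at most $1$. So in the i.i.d.\ model, by McDiarmid's inequality, $\OPT$ exceeds its mean by $\epsilon n$ with probability $e^{-\Omega(n)}$. A union bound and a rescaling of $\epsilon$ give (b).
\end{proof}

\section{Proof of the Hardness Result}\label{app:hard}

Let $d=30000$, and split $m$ advertisers into $m/d$ groups of size $d$. Each advertiser has a private type of rate $1$. Each group has a type of rate $1$ adjacent to its members. One universal type, of rate $\lfloor m/e\rfloor-m/d$, is adjacent to everyone. We let $m\to\infty$ and work in the Poisson model. An algorithm for the i.i.d.\ model can be run on the first $n$ Poisson arrivals, and this changes the expectations of $\ALG$ and $\OPT$ by only $O(\sqrt m)$.

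\delineated{Bounding $\OPT$} Match private impressions first, then group impressions, then universal ones. After the first step a group has $B\sim\mathrm{Bin}(d,1/e)$ unmatched members, and it independently receives $P\sim\Po(1)$ group impressions. The expected number of these that it wastes is
\[
\omega=\E\,(P-B)^+\le\E\,100^{P-B}=e^{99}(1-0.99/e)^d\le e^{99-0.4528d}.
\]
After the second step, the number of unmatched advertisers has mean $m/e-(1-\omega)m/d$. Both this number and the number of universal impressions have variance $O(m)$. Hence
\[
\E[\OPT]\ge(1-\omega/d)\,m-O(\sqrt m).
\]

\delineated{Bounding $\ALG$} Fix any online algorithm. Call an advertiser {\em fresh} if it is unmatched and its private type has not yet arrived. Let $Z(t)$ be the expected number of fresh advertisers at time $t$, and let $H(t)$ be the expected number of groups with no fresh member. Then $\E[\ALG]\le m-Z(1)$.

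An impression makes at most one advertiser cease to be fresh, and can do so only if it has a fresh neighbor. So $Z'\ge-Z-m/e+H$. The function $z(t)=(1+1/e)e^{-t}-1/e$ satisfies $z'=-z-1/e$, with $z(0)=1$, $z(3/4)<0.28$ and $z(1)=1/e^2$. Thus $\Delta=Z-mz$ satisfies
\[
\Delta(0)=0,\qquad (e^t\Delta)'\ge e^tH\ge0 .
\]
We claim that $\Delta(1)\ge\omega m/d$. If $Z(3/4)\ge0.29m$, then $\Delta(1)\ge0.01e^{-1/4}m$, which suffices. Otherwise, at time $3/4$ a uniformly random group has fewer than $0.29d$ fresh members in expectation. For $t\ge0.99$, a group with $j$ fresh members at time $3/4$ has none at time $t$ with conditional probability at least $(1-e^{-0.24})^j\ge e^{-1.545j}$, because of private arrivals alone. By Jensen's inequality, $H(t)\ge(m/d)\,e^{-0.4481d}$ on $[0.99,1]$. Therefore
\[
\Delta(1)\ \ge\ 0.009\,(m/d)\,e^{-0.4481d}\ \ge\ 0.009\,e^{0.0047d-99}\,\omega m/d\ \ge\ \omega m/d ,
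\]
since $0.0047d-99=42$. This proves the claim. It follows that
\[
\frac{\E[\ALG]}{\E[\OPT]}\le\frac{1-e^{-2}-\omega/d}{1-\omega/d}+o(1).
\]
The fraction on the right is a constant smaller than $1-e^{-2}$, because $\omega>0$. Theorem~\ref{thm:hard} follows.\hfill$\square$

\section{The Surplus Function}\label{app:sigma}

We prove Fact~\ref{fact:sigma} for
\[
\sigma(y)=y^2(1-y)^2q(y),\qquad q(y)=\min\Big\{0.365+0.8y,\ \ 0.64+0.25y,\ \ \frac{8-5y}{6}\Big\}.
\]
The breakpoints of $q$ are $0.5$ and $0.64$. We have $0<q\le0.8$, so $\sigma\le\frac1{20}$. Write $x=1-y$.

\delineated{Part (i)} Since $2+y-y^2(8-5y)=x^2(2+5y)\ge0$, we have
\[
\sigma\le\frac{x^2(2+y)}6=\frac{x^2}2-\frac{x^3}6\le e^{-x}-1+x=e^{y-1}-y .
\]
Thus $y\le p\le e^{y-1}\le1$. The function $p\mapsto p(y-\ln p)$ increases on this range, so $g\ge y\,(y-1-\ln y)$. Next,
\[
-\ln y\ \ge\ \frac{3(1-y^2)}{1+4y+y^2}\qquad(0<y\le1),
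\]
because the difference vanishes at $1$ and has derivative $-x^4/\big(y(1+4y+y^2)^2\big)$. It follows that
\[
g\ge\frac{yx^2(2+y)}{1+4y+y^2}>0,\qquad\text{and so}\qquad\frac\sigma g\le yq\,\Big(2+y-\frac3{2+y}\Big).
\]
Substituting $\sigma'=2yx(1-2y)q+y^2x^2q'$ gives $\nu-\sigma/g\ge y\,(1-L)$, where
\[
L=q\,\Big(4-6y+6y^2-y^3-\frac3{2+y}\Big)+yx^2q' .
\]
It remains to check that $L\le1$. We bound the convex function $3/(2+y)$ below by its tangents at $\frac12$ and at $1$. This shows that the bracket is at most $2.56-5.52y+6y^2-y^3$, and also at most $2-\frac{10}3x+3x^2+x^3$. We use the first bound on the first two pieces and the second bound on the third.
\begin{itemize}
\item On $[0,0.5]$,
\[
1-L\ \ge\ 0.001125+(0.5-y)\,(0.12895-1.4085y+4.835y^2-0.8y^3).
\]
The cubic is at least $0.12895-1.4085y+4.435y^2$, which has negative discriminant and is therefore positive.
\item On $[0.5,0.64]$, $\;L\le1.6384-2.6428y+1.96y^2+1.11y^3-0.25y^4$. This polynomial is convex there, and its values at the endpoints are below $0.931$ and $0.999$.
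\item On $[0.64,1]$, $\;L\le1-x^2\big(\frac{19}9-\frac{23}6x-\frac56x^2\big)\le1$, since $x\le0.36$.
\end{itemize}

\delineated{Part (ii)} From $Y'\le1.05+Y$ we get $Y(1)\le1.05(e-1)<2$. Extend $\sigma$ with period $1$. The time at which $Y$ reaches $1.7546$ is
\[
\int_0^{1.7546}\frac{dz}{1+z+\sigma(z)}
=\ln2.7546-\int_0^{1.7546}\frac{\sigma\,dz}{(1+z)(1+z+\sigma)}
\le\ln2.7546-\int_0^{1.75}\frac{\sigma\,dz}{(1.025+z)^2}.
\]
On any interval, Jensen's inequality bounds the last integral below by $M/(1.025+\bar z)^2$, where $M=\int\sigma$ and $\bar z=\frac1M\int z\sigma$. Integrating the polynomials gives the following values.
\begin{center}
\begin{tabular}{c|cccc}
interval & $[0,0.5]$ & $[0.5,0.64]$ & $[0.64,0.75]$ & $[0.75,1]$\\\hline
$M\ge$ & $0.01066$ & $0.00649$ & $0.00372$ & $0.00224$\\
$\bar z\le$ & $0.358$ & $0.569$ & $0.691$ & $0.816$
\end{tabular}
\end{center}
These four intervals contribute more than $0.01005$. The first three, shifted by $1$, contribute more than $0.00334$. Since $\ln2.7546<1.0133$, the time is less than $1.0133-0.01339<1$. Hence $Y(1)>1.7546$.\hfill$\square$

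\end{document}
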